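\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[a4paper,centering]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\rf}{\mathsf{s}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\begin{document}
\title[Energy cascade with mildly degenerate viscosity]{Energy cascade for
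the 3D stochastic Navier--Stokes equations with mildly degenerate viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We consider the 3D stochastic Navier--Stokes equations in a generic box with
free-slip walls, with the viscosity removed from all wave numbers below an
arbitrary threshold $N$. We prove that stationary solutions exist and that
their energy has moments of all orders. Hence the nonlinearity carries to the
small scales all the energy injected below $N$, and Kolmogorov's $4/5$ law
holds for $1/N\ll\ell\ll1$, with no hypothesis on the stationary solution. The
proof shows that the noise, amplified by the elliptical instability, drives the
fluid away from every Euler flow confined to the undamped modes.
\end{abstract}
\maketitle

\section{Introduction}

An invariant measure of the randomly forced three dimensional Navier--Stokes
equations is meant to describe a turbulent fluid in its steady regime.
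Stationary solutions were constructed by Flandoli and G\k{a}tarek \cite{FG}. As
uniqueness of weak solutions is not available, the ergodic theory has been built
for Markov selections, first with a non-degenerate noise \cite{DPD,FR,R} and
then, by Romito and Xu \cite{RX}, with a noise that misses finitely many modes
(see also \cite{ADX}). These theorems do not tell what the steady regime looks
like. In particular they do not detect its main expected feature, the cascade of
energy from the forced scales to much smaller ones. In all of them the energy
stays bounded because viscosity acts on every mode, and the nonlinearity has no
part in that bound.

\medskip
What is known about the cascade in this setting is conditional. Bedrossian, Coti
Zelati, Punshon-Smith and Weber \cite{BCPW} proved that stationary solutions obey
Kolmogorov's $4/5$ law as the viscosity $\nu$ tends to zero, provided that
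$\nu\E|u|_{L^2}^2\to0$. This hypothesis says that viscosity removes a negligible
amount of energy at any fixed scale. A direct way to test the mechanism behind it
is to switch the viscosity off for wave numbers $|k|\le N$, as in the spectral
viscosity methods of \cite{Tad,GP}, and to ask whether a steady regime still
exists. If it does, all the energy injected below $N$ has to cross the wave
number $N$.

\medskip
Bedrossian and Liss \cite{BL} studied this question in finite dimension. They
obtained stationary measures for the Lorenz-96 model, for a shell model and for
Galerkin truncations of the two dimensional equations, each with a few undamped
modes. In \cite{BBCL} a fixed proportion of the modes may be undamped, but the
Euler nonlinearity is replaced by a generic quadratic one. See also \cite{FGH} for
the Lorenz system and \cite{EHS} for deterministic planar flows. We know of no such
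result for the three dimensional equations, and this paper gives one for every
$N$. The model case is
\begin{equation}\label{e:NSE}
\begin{cases}
\dot u-\nu\Delta(Id-\pi_N)u+(u\cdot\nabla)u+\nabla p=\dot\eta,\\
\Div u=0,
\end{cases}
\end{equation}
in a rectangular box with free-slip walls, where $\pi_N$ is the projection on the
wave numbers $|k|\le N$. The box has to satisfy a non-resonance condition that
holds for almost all side lengths. The noise $\dot\eta$ is white in time and, as
in \cite{RX}, it forces all but finitely many modes with amplitudes that decay no
faster than some power. It does not depend on $N$, and it may put an arbitrarily
large share of its energy into the largest scales. We prove that the energy of
every solution is bounded on average in time and that stationary solutions exist.
Each of them has an exactly known energy flux through every wave number up to $N$,
and satisfies the $4/5$ law with an explicit error. In two dimensions the same
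statement is false as soon as $N$ is large (Remark~\ref{r:sharp}).

\medskip
As in \cite{BL}, the goal is to show that a state of large size $R$ dissipates, on
average over a short time, much more than the noise injects. If it does not, the
flow stays close to an Euler solution with finitely many Fourier modes. A convex
hull argument, of the kind used in \cite{EHS,KY}, shows that in the box these
solutions are planar arrays of vortices. The vortices have elliptical cores, and so
are subject to the three dimensional short wave instability found by Pierrehumbert
and Bayly \cite{Pie,Bay}. We follow it with a geometric optics expansion, as in
\cite{FV,LH}, for $\log R$ turnover times. The main difficulty is that the noise is
extremely weak at this energy, while the distance of the flow from the vortex array
is only known to be a small negative power of $R$. The large scales could thus act
as a feedback that cancels the noise. We exclude this by showing that, on the event
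that little energy is dissipated, the large scales are determined by the initial
condition with an error far below the level of the noise. No uniqueness of solutions
is needed.

\medskip
The result falls short of a proof of the cascade for the usual viscosity. Our bound
on the energy depends on $N$, whereas Kolmogorov's theory predicts that it does not,
and the hypothesis of \cite{BCPW} remains open. The geometry is also used in an
essential way. The box problem is the periodic problem with three mirror symmetries.
Without them there are further finite mode Euler solutions, namely shear flows and
Beltrami flows \cite{KY}, and we do not treat those.

\medskip
Section~\ref{s:results} states the assumptions and the main results
(Theorems~\ref{t:energy}, \ref{t:cascade} and~\ref{t:ergodic}).
Section~\ref{s:dissipation} proves the lower bound on the dissipation, up to
Lemma~\ref{l:packet}, which is the subject of Section~\ref{s:elliptic}.
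Section~\ref{s:moments} turns that bound into moment estimates. The appendix
classifies the finite mode Euler flows and proves two auxiliary results.

\section{Description of the problem and main results}\label{s:results}

\subsection{Settings and notations}

Given $L_1,L_2,L_3>0$, let $\T=\prod_i\R/2\pi L_i\Z$, with Lebesgue measure
normalized to mass one. Let $\rf_i$ be the reflection of $\R^3$ that changes the sign
of the $i$-th coordinate. We denote by $H$ the space of divergence-free fields
$u\in L^2(\T;\R^3)$ such that
\[
u(\rf_ix)=\rf_iu(x),\qquad i=1,2,3,
\]
with norm $|\cdot|$ and scalar product $\la\cdot,\cdot\ra$. Smooth elements of $H$ are
flows in the box $\prod_i(0,\pi L_i)$ with free-slip boundary conditions, extended by
reflection. Let $\mathcal P$ be the Leray projection, $A=-\Delta$ on $H$,
$V_s=D(A^{s/2})$ with norm $|u|_s=|A^{s/2}u|$, and $B(u,v)=\mathcal P(u\cdot\nabla)v$.

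Fix an orthonormal basis $(e_j)$ of $H$ such that the Fourier transform of $e_j$ is
carried by the mirror images of one wave vector $k_j\in\prod_iL_i^{-1}\Z$. Then
$Ae_j=|k_j|^2e_j$. The projection on the span of the $e_j$ with $|k_j|\le K$ is
$\pi_K$. Every $k_j$ has at least two non-zero coordinates (see
Subsection~\ref{ss:geometry}). If it has exactly two, say $k_j=(p_1,p_2,0)$ with
$p_1,p_2>0$, then $e_j$ is a multiple of
\begin{equation}\label{e:cell}
\bigl(p_2\sin p_1x_1\cos p_2x_2,\ -p_1\cos p_1x_1\sin p_2x_2,\ 0\bigr).
\end{equation}
In this case we call $e_j$ and $-e_j$ \emph{cells}. A cell $U$ satisfies $B(U,U)=0$.

We study the equation
\begin{equation}\label{e:abs}
du+[Du+B(u,u)]\,dt=Q\,dW_t,
\end{equation}
where $W$ is a cylindrical Wiener process on $H$, $De_j=d_je_j$ and $Qe_j=q_je_j$.

\begin{assumption}\label{a:main}
There are $\alpha\ge1$ and positive numbers $N,\nu,\nu',N_0,c_0,\beta$ such that
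\begin{itemize}
\item[{[A1]}] (non-resonant box) $L_1^{-2},L_2^{-2},L_3^{-2}$ are linearly independent
over the rationals,
\item[{[A2]}] (viscosity) $0\le d_j\le\nu'|k_j|^{2\alpha}$ for all $j$, and
$d_j\ge\nu|k_j|^{2\alpha}$ if $|k_j|>N$,
\item[{[A3]}] (noise) $\ep:=\frac12\sum_jq_j^2<\infty$, and $|q_j|\ge c_0|k_j|^{-\beta}$
if $|k_j|>N_0$.
\end{itemize}
\end{assumption}

Equation \eqref{e:NSE} is the case $\alpha=1$, $D=\nu A(Id-\pi_N)$. The number $\ep$ is
the mean rate at which the noise injects energy. Assumption~\ref{a:main} is in force
throughout. Constants denoted by $C$ may change from line to line. They depend only on
the box, on $Q$ and on $N,\alpha,\nu,\nu'$. In particular they are uniform over all the
operators $D$ allowed by [A2]. We fix once and for all
\[
\delta=\tfrac1{20}.
\]

\subsection{Martingale solutions}

\begin{defn}\label{d:sol}
A \emph{solution} of \eqref{e:abs} consists of a probability space with a filtration
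$(\mathcal B_t)$, a cylindrical $(\mathcal B_t)$-Wiener process $W$, and an adapted,
weakly continuous, $H$-valued process $u\in L^2_{loc}([0,\infty);V_\alpha)$ such that
almost surely
\begin{enumerate}
\item equation \eqref{e:abs} holds when tested with each $e_j$,
\item there is an adapted, right-continuous, non-decreasing process $\Lambda\ge0$ such that
\[
\mathcal E_t:=|u_0|^2+2\ep t+2\int_0^t\la Qu,dW\ra-2\int_0^t\la Du,u\ra\,ds-\Lambda_t
\]
equals $|u_t|^2$ for almost every $t$.
\end{enumerate}
A solution is \emph{stationary} if the law of $u$ is invariant under time shifts.
\end{defn}

Property (2) is the almost sure energy inequality of Leray type. By weak continuity it
gives $|u_t|^2\le\mathcal E_t$ for all $t$. Solutions exist for every initial condition
$x\in H$, by Galerkin approximation and compactness (see \cite{FG}, and
\cite[Proposition 5.3]{Ag} for the pathwise inequality). Our estimates hold for all
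solutions, so they do not depend on a selection.

\subsection{Main results}

\begin{thm}[Bounded energy]\label{t:energy}
There is a constant $C$ with the following properties.
\begin{enumerate}
\item Every solution with $u_0=x\in H$ satisfies, for $t\ge1$,
\[
\frac1t\int_0^t\E\,\mathrm e^{|u_s|^\delta}\,ds\le C\Bigl(1+\frac{\mathrm e^{2|x|^\delta}}t\Bigr).
\]
\item Every stationary solution satisfies $\E\,\mathrm e^{|u|^\delta}\le C$ and
$\E\la Du,u\ra\le\ep$.
\item There is at least one stationary solution.
\end{enumerate}
\end{thm}

\begin{proof}
We use Proposition~\ref{p:moments} and its notation. Claim (1) follows by taking
$\lambda=1/t$ and letting $n\to\infty$. For a stationary solution the proposition gives
$\E(\theta^2G)(|u|^2)\le C+C\lambda\sup F$. Letting $\lambda\to0$ and then $n\to\infty$
yields the first bound in (2). The second one follows by taking expectations in the
definition of $\mathcal E_t$.

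For (3), the operators $D+\frac1nA^\alpha$ satisfy [A2] uniformly in $n$. They are
coercive, so the corresponding equations have stationary solutions $u^n$, which are limits
of stationary Galerkin approximations \cite{FG}. By (2), $\E|u^n|_\alpha^2$ and all the
moments of $|u^n|$ are bounded uniformly in $n$. The compactness argument of \cite{FG} then
gives a subsequence that converges, on a new probability space, in $L^2_{loc}([0,\infty);H)$
to a stationary process $u$ with property (1) of Definition~\ref{d:sol}. The stochastic
integrals converge in probability and the dissipation is lower semicontinuous, so the energy
inequality holds between almost every pair of times. After a shift of the origin of time,
$u$ has property (2) as well.
\end{proof}

The energy flux through the wave number $K$ and the third order longitudinal structure
function are
\[
\Pi_K(u)=\la B(u,u),\pi_Ku\ra,\qquad
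\mathcal S_\ell(u)=\int_{\mathbf S^2}\int_\T\bigl[(u(x+\ell n)-u(x))\cdot n\bigr]^3\,dx\,dn,
\]
where $dn$ is the uniform probability on the sphere.

\begin{thm}[Energy cascade]\label{t:cascade}
Suppose that $d_j=0$ whenever $|k_j|\le N$. Then every stationary solution satisfies
\begin{equation}\label{e:flux}
\E\,\Pi_K(u)=\frac12\sum_{|k_j|\le K}q_j^2\qquad\text{for all }K\le N,
\end{equation}
and, for all $\ell>0$ and with an absolute constant $C_0$,
\begin{equation}\label{e:45}
\Bigl|\frac{\E\,\mathcal S_\ell(u)}\ell+\frac45\ep\Bigr|
\le\sum_jq_j^2\min\{1,|k_j|^2\ell^2\}+\frac{C_0\,\ep}{(N\ell)^3}.
\end{equation}
\end{thm}

For a fixed noise, the right-hand side of \eqref{e:45} tends to zero as $\ell\to0$ and
$N\ell\to\infty$. This is the $4/5$ law, on an inertial range that can be made arbitrarily
long.

\begin{proof}
Put $u_j=\la u,e_j\ra$. The moments of $|u|$ are finite by Theorem~\ref{t:energy}, so
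It\^o's formula for $u_j^2$ and stationarity give
\[
\E\bigl[\la B(u,u),e_j\ra u_j\bigr]=\tfrac12q_j^2-d_j\E u_j^2 .
\]
Summing over $|k_j|\le K$ proves \eqref{e:flux}. By Lemma~\ref{l:45},
\[
\E\,\mathcal S_\ell(u)=-\frac45\,\ell\sum_j\bigl(\tfrac12q_j^2-d_j\E u_j^2\bigr)\,\mathfrak m(|k_j|\ell),
\]
where $|1-\mathfrak m(r)|\le\min\{2,r^2\}$ and $|\mathfrak m(r)|\le C_0r^{-3}$. Since
$\sum_jd_j\E u_j^2\le\ep$, and only wave numbers above $N$ contribute to this sum,
\eqref{e:45} follows.
\end{proof}

When the viscosity on the small scales is strong enough for well-posedness, the steady
regime is unique. Given Theorem~\ref{t:energy}, this follows from a known coupling argument,
which we give in Subsection~\ref{ss:aux}.

\begin{thm}[Ergodicity]\label{t:ergodic}
Suppose that $\alpha\ge\frac54$ and that $q_j\ne0$ for all $j$. Then \eqref{e:abs} has a
pathwise unique solution for each $x\in H$, and exactly one invariant measure. The stationary
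solution satisfies $\E\la Du,u\ra=\ep$.
\end{thm}

\begin{rem}\label{r:sharp}
Both the third dimension and some non-degeneracy of the noise are needed. Consider
\eqref{e:NSE} in a rectangle of the plane, with $\ep_1=\frac12\sum|k_j|^2q_j^2<\infty$. A
stationary solution with finite enstrophy obeys the balances of energy and enstrophy,
$\sum d_j\E u_j^2=\ep$ and $\sum|k_j|^2d_j\E u_j^2\le\ep_1$. Hence there is none if
$N^2>\ep_1/\ep$. In three dimensions, if the noise acts only on one undamped cell $e_j$, then
$u_t=q_j\la W_t,e_j\ra e_j$ is a solution, and claim (1) of Theorem~\ref{t:energy} fails for it.
\end{rem}

\section{Dissipation at large energy}\label{s:dissipation}

The following estimate is the core of the paper.

\begin{thm}\label{t:diss}
There are constants $C_*$, $R_0$ and $C$ such that the following holds. Let $u$ be a solution
with $u_0=x$, suppose that $R:=|\pi_Nx|\ge R_0$, and put $T=C_*R^{-1}\log R$. Then
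\[
\Prob\Bigl[\int_0^T|(Id-\pi_N)u_t|_1^2\,dt\le R^{2\delta}T\Bigr]\le CR^{-1/8}.
\]
\end{thm}

The proof uses only the equation, path by path, and the law of $W$. It relies on two results.
The first is proved in Subsection~\ref{ss:geometry}.

\begin{prop}\label{p:euler}
A solution of $\dot v+B(v,v)=0$ on a time interval, with values in $\pi_NH$, is either zero or a
constant multiple of a cell.
\end{prop}

The second provides a solution of the adjoint linearized Euler equation that decays
exponentially and stays at a moderately high frequency. It is proved in
Section~\ref{s:elliptic}. We write
\[
\LL_vw=-B(v,w)-B(w,v),\qquad
\LL_v^*\varphi=\mathcal P\bigl(v\cdot\nabla\varphi-(\nabla v)^T\varphi\bigr),
\]
where $\nabla v$ is the matrix $(\partial_lv_i)_{il}$.

\begin{lem}\label{l:packet}
For every cell $U\in\pi_NH$ there is $\sigma>0$ with the following property. Let $0<\kappa\le c$,
$N'>0$ and an integer $m\ge1$ be given, and let $R$ be large enough, depending on them. Put
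$h=R^{-\kappa}$ and $S_1=\sigma^{-1}\log R$. If $\bar v:[0,S_1]\to\pi_NH$ is continuous and
$|\bar v-U|\le R^{-c}$, then there is $\varphi\in C^1([0,S_1];V_m)$ such that
\begin{align}
&|\varphi(s)|_m\le h^{-m-1}\mathrm e^{-\sigma s}&&\text{for }0\le s\le S_1,\label{e:pk1}\\
&|\varphi(s)|\ge h&&\text{for }0\le s\le1,\label{e:pk2}\\
&|\partial_s\varphi+\LL^*_{\bar v}\varphi|+|\pi_{N'}\varphi|\le R^{-3}&&\text{for }0\le s\le S_1.\label{e:pk3}
\end{align}
\end{lem}

\begin{proof}[Proof of Theorem~\ref{t:diss}]
The constant $C_*$ will be fixed in Step 3, and $R$ is always taken large. We use the time
$s=Rt$, which ranges in $[0,S]$ with $S=C_*\log R$. Write $u=Rv+w$ with $v=R^{-1}\pi_Nu$, and put
$\eta(s)=QW_{s/R}$. The equation becomes
\begin{equation}\label{e:resc}
u(s)=x+\eta(s)+\int_0^s\bigl[-RB(v,v)+\LL_vw-R^{-1}B(w,w)-R^{-1}Du\bigr]\,ds'.
\end{equation}
For $S'\le S$, we say that a pair of paths $(u,\eta)$ is \emph{quiet on} $[0,S']$ if it solves
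\eqref{e:resc} there and
\[
\int_0^{S'}|w|_1^2\,ds\le R^{2\delta}S,\qquad\sup_{s\le S'}|\eta(s)|\le1 .
\]
In that case $\int_0^{S'}|w|\,ds\le CR^\delta S$. \emph{Quiet} alone means quiet on $[0,S]$. Since
$\Prob[\sup_{s\le S}|\eta|>1]\le CT$, it is enough to bound the probability that $(u,\eta)$ is quiet.
Put $\omega=R^{2\delta-1}$.

\medskip\noindent\emph{Step 1: the low modes follow the truncated Euler equation.}
If $(u,\eta)$ is quiet on $[0,S']$, then on this interval
\begin{equation}\label{e:low}
v(s)=v(0)-\int_0^s\pi_NB(v,v)\,ds'+y(s),\qquad |y(s)|+\bigl||v(s)|-1\bigr|\le\omega .
\end{equation}
Indeed, define $y$ by the first identity and apply $R^{-1}\pi_N$ to \eqref{e:resc}. We have
$|\pi_N\LL_vw|\le C|v||w|$ and $|\pi_NB(w,w)|\le C|w|^2$. So, as long as $|v|\le2$, the total
variation of $y-R^{-1}\pi_N\eta$ is at most $CR^{\delta-1}S$. Because $\la B(v,v),v\ra=0$, the same
bound holds for the total variation of $|v-R^{-1}\pi_N\eta|^2$. As $|v(0)|=1$, this proves
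\eqref{e:low}.

\medskip\noindent\emph{Step 2: a quiet path stays near a cell.}
Let $\Phi_s$ be the flow of $\dot v=-\pi_NB(v,v)$ on $\pi_NH$, let $\pi'=\pi_{2N}-\pi_N$, and define
\[
\mathcal F(v)=\int_0^1\!\!\int_0^1\Bigl|\int_a^b\pi'B(\Phi_sv,\Phi_sv)\,ds\Bigr|^2da\,db,
\qquad v\in\pi_NH .
\]
This function is real analytic. It vanishes if and only if $s\mapsto\Phi_sv$ solves the full Euler
equation on $[0,1]$. By Proposition~\ref{p:euler} its zero set $\mathcal C$ consists of the origin and
of the lines spanned by the cells of $\pi_NH$. The \L ojasiewicz inequality \cite[Theorem 6.4]{BM}
states that on a compact set a real analytic function dominates some power of the distance to its zero
set. So there is $M\ge1$ such that
\[
\dist(v,\mathcal C)^M\le C\mathcal F(v)\qquad\text{for }|v|\le2 .
\]
Let $(u,\eta)$ be quiet. Applying $R^{-1}\pi'$ to \eqref{e:resc} gives, for $a,b\in[0,S]$,
\[
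\Bigl|\int_a^b\pi'B(v,v)\,ds\Bigr|\le R^{-1}\bigl(|w(a)|+|w(b)|\bigr)+C\omega .
\]
By \eqref{e:low} and Gronwall's lemma, $|v(s_0+s)-\Phi_sv(s_0)|\le C\omega$ for $s\le1$ and
$s_0\le S-1$. Hence $\mathcal F(v(s_0))\le C\omega^2$. Now $v$ is continuous, its norm is within $\omega$
of $1$, and $\pi_NH$ contains finitely many cells. Therefore, with $c=1/(2M)$, there is a cell $U$ such that
\begin{equation}\label{e:near}
|v(s)-U|\le R^{-c}\qquad\text{for }s\le S-1 .
\end{equation}
This cell is determined by $x$. If no quiet pair exists there is nothing to prove. Otherwise we choose one,
and call $\bar v$ and $\bar y$ the corresponding functions in \eqref{e:low}. They are deterministic.

\medskip\noindent\emph{Step 3: all quiet paths have nearly the same low modes.}
Let $\sigma$ be given by Lemma~\ref{l:packet}, and let $\mathcal M=\pi_N\LL_U$, acting on $\pi_NH$. Choose
$\gamma\in(0,\delta\sigma]$ that is not the real part of an eigenvalue of $\mathcal M$. Put
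\[
S_1=\sigma^{-1}\log R,\qquad S_2=S_1+\gamma^{-1}\log R .
\]
We fix $C_*$ so that $S_2\le S-1$ for each cell of $\pi_NH$. We claim that every quiet pair satisfies
\begin{equation}\label{e:predict}
|v(s)-\bar v(s)|\le CR^{3\delta-1}\qquad\text{for }s\le S_1 .
\end{equation}
Put $z=(v-y)-(\bar v-\bar y)$. We have $B(\bar v,\bar v)-B(v,v)=\LL_{(v+\bar v)/2}(v-\bar v)$. So
\eqref{e:low} and \eqref{e:near} give, on $[0,S_2]$,
\[
\dot z=\mathcal Mz+r,\qquad|r|\le CR^{-c}|z|+C\omega,\qquad z(0)=0,\qquad|z|\le1 .
\]
Let $P_+$ and $P_-$ be the spectral projections of $\mathcal M$ for the eigenvalues with real part above
and below $\gamma$. As in the Lyapunov--Perron method, we integrate $P_-z$ forward and $P_+z$ backward:
\[
z(s)=\int_0^s\mathrm e^{(s-s')\mathcal M}P_-r\,ds'-\int_s^{S_2}\mathrm e^{(s-s')\mathcal M}P_+r\,ds'
+\mathrm e^{(s-S_2)\mathcal M}P_+z(S_2).
\]
For $z^*=\sup_{s\le S_2}\mathrm e^{-\gamma s}|z(s)|$ this yields
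$z^*\le C(R^{-c}z^*+\omega+\mathrm e^{-\gamma S_2})$. Since $\mathrm e^{-\gamma S_2}\le R^{-1}$, we get
$z^*\le C\omega$. Finally $\mathrm e^{\gamma S_1}\le R^\delta$, and \eqref{e:predict} follows.

\medskip\noindent\emph{Step 4: a Gaussian variable has to be small.}
Fix an integer $m\ge\max\{3,2\alpha,\beta\}$, and put $\kappa=\min\{c,\frac1{16(m+2)}\}$ and
$N'=\max\{2N,N_0\}$. Let $\varphi$ be the deterministic function that Lemma~\ref{l:packet} associates with
$\bar v$. Testing \eqref{e:resc} with $\varphi$ gives, for $s\le S_1$,
\begin{equation}\label{e:test}
\la u(s),\varphi(s)\ra=\la x,\varphi(0)\ra+\int_0^s\la\varphi,d\eta\ra+\int_0^s(I_1+I_2+I_3)\,ds',
\end{equation}
where
\begin{align*}
I_1&=\la u,\partial_s\varphi+\LL_{\bar v}^*\varphi\ra-\la R\LL_{\bar v}v+RB(v,v)+Dv,\varphi\ra,\\
I_2&=\la\LL_{v-\bar v}w,\varphi\ra,\\
I_3&=-R^{-1}\la B(w,w)+Dw,\varphi\ra .
\end{align*}
Suppose that $(u,\eta)$ is quiet. The fields $\LL_{\bar v}v$, $B(v,v)$ and $Dv$ belong to $\pi_{N'}H$, so
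\eqref{e:pk3} gives $|I_1|\le CR^{-3}(R+|w|)$. By \eqref{e:predict} and \eqref{e:pk1},
\[
|I_2|\le CR^{3\delta-1}h^{-m-1}|w|,\qquad|I_3|\le CR^{-1}h^{-m-1}\bigl(|w|^2+|w|\bigr).
\]
So the last integral in \eqref{e:test} is at most $CSR^{4\delta-1}h^{-m-1}$ in absolute value. For
$s\in[S_1-1,S_1]$ we have $\mathrm e^{-\sigma s}\le CR^{-1}$, whence
\[
|\la u(s),\varphi(s)\ra|\le CR^{-2}+CR^{-1}h^{-m-1}|w(s)| .
\]
Average \eqref{e:test} over $s\in[S_1-1,S_1]$. With $\chi(s)=\min\{1,S_1-s\}$, we find that the random variable
\[
Z=\la x,\varphi(0)\ra+\int_0^{S_1}\chi\,\la\varphi,d\eta\ra
\]
satisfies $|Z|\le R^{5\delta-1}h^{-m-1}$ whenever $(u,\eta)$ is quiet.

On the other hand $Z$ is Gaussian, with variance at least $R^{-1}\int_0^1|Q\varphi|^2\,ds$. For $s\le1$,
interpolation and \eqref{e:pk1}--\eqref{e:pk2} give $|\varphi|_{-m}\ge|\varphi|^2/|\varphi|_m\ge h^{m+3}$. By
[A3] and \eqref{e:pk3},
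\[
|Q\varphi|\ge C^{-1}|\varphi|_{-m}-CR^{-3}\ge C^{-1}h^{m+3}.
\]
The density of $Z$ is thus bounded by $CR^{1/2}h^{-m-3}$, and
\[
\Prob\bigl[(u,\eta)\text{ is quiet}\bigr]\le CR^{5\delta-\frac12}h^{-2m-4}\le CR^{-\frac14+\frac18}.\qedhere
\]
\end{proof}

\section{Elliptical instability and proof of Lemma \ref{l:packet}}\label{s:elliptic}

Let $U$ be a multiple of \eqref{e:cell}. The point $x_0=(\frac\pi{2p_1},\frac\pi{2p_2},\frac{\pi L_3}2)$ lies
inside the box and $U(x_0)=0$. Put $M_0=\nabla U(x_0)$. After a permutation and a reflection of the coordinates,
$M_0$ is a positive multiple of
\begin{equation}\label{e:M0}
\begin{pmatrix}0&-E&0\\E^{-1}&0&0\\0&0&0\end{pmatrix},\qquad E=\min\{p_1/p_2,\,p_2/p_1\}.
\end{equation}
By [A1] we have $E<1$. So $\mathrm e^{sM_0}$ is periodic in $s$, and the streamlines near $x_0$ are close to
ellipses that are not circles.

\subsection{Plane waves on an elliptical vortex}

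For a matrix $M$ and a vector $\xi\ne0$, define
\[
\mathcal A(M,\xi)a=M^Ta-\frac{\xi\cdot(M^T-M)a}{|\xi|^2}\,\xi .
\]
If $\dot\xi=-M^T\xi$ and $\dot a=\mathcal A(M,\xi)a$, then $\xi\cdot a$ is constant. The next lemma is the
elliptical instability of \cite{Pie,Bay}, in its adjoint form. The reduction to a second order equation is
classical \cite{Wal,BHL}. We need the instability for every eccentricity, and we include a proof.

\begin{lem}\label{l:floquet}
There are $\sigma>0$ and a periodic solution $\xi^0\ne0$ of $\dot\xi=-M_0^T\xi$ such that the system
$\dot a=\mathcal A(M_0,\xi^0)a$ has the following properties.
\begin{enumerate}
\item Its propagator from time $s'$ back to time $s\le s'$ has norm at most $C\mathrm e^{\sigma(s'-s)}$.
\item It has a real solution $a^0$ with $\xi^0\cdot a^0=0$ and
$C^{-1}\mathrm e^{-\sigma s}\le|a^0(s)|\le C\mathrm e^{-\sigma s}$.
\end{enumerate}
\end{lem}

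\begin{proof}
By rescaling time we may assume that $M_0$ is the matrix \eqref{e:M0}. Take
\[
\xi=\xi^0(s)=(E^{-1/2}\cos s,\ E^{1/2}\sin s,\ \mu),
\]
with $\mu>0$ to be chosen. Since $\xi\cdot a$ is conserved, the planes $\xi^\perp$ are invariant and one Floquet
multiplier equals $1$. By Floquet theory it suffices to show that the multipliers on $\xi^\perp$ are
$\mathrm e^{\pm2\pi\sigma}$ with $\sigma>0$. We may check this on the dual system
\[
\dot b=-M_0b+2\,\frac{\xi\cdot M_0b}{|\xi|^2}\,\xi,\qquad\xi\cdot b=0,
\]
because $a\cdot b$ is constant when $a\perp\xi$.

Put $r=\xi_1^2+\xi_2^2$, $\Omega=E+E^{-1}$ and $\zeta=\xi_1b_2-\xi_2b_1$. The pair $(\zeta,b_3)$ determines $b$,
since
\[
(b_1,b_2)=r^{-1}\bigl[-\mu b_3(\xi_1,\xi_2)+\zeta(-\xi_2,\xi_1)\bigr].
\]
Using $\xi\cdot M_0b=-\dot\xi\cdot b$ and $\xi_1\dot\xi_2-\xi_2\dot\xi_1=1$, we obtain
\[
\dot\zeta=\Omega\mu b_3,\qquad\dot b_3=\frac{\mu^2\dot r\,b_3-2\mu\zeta}{r(r+\mu^2)} .
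\]
This is equivalent to the Hill equation
\begin{equation}\label{e:hill}
\frac d{ds}(p\dot\zeta)+q\zeta=0,\qquad p=1+\frac{\mu^2}r,\quad q=\frac{2\Omega\mu^2}{r^2}.
\end{equation}
Its coefficients are even and $\pi$-periodic. Let $\zeta_e$ and $\zeta_o$ be the solutions for which
$(\zeta,p\dot\zeta)$ equals $(1,0)$ and $(0,1)$ at $s=0$. By evenness and constancy of the Wronskian, the monodromy
matrix over $[-\frac\pi2,\frac\pi2]$ has determinant $1$ and trace
\[
4\,\zeta_e(\tfrac\pi2)\,(p\dot\zeta_o)(\tfrac\pi2)-2 .
\]
So it is enough to find $\mu$ for which $\zeta_e(\frac\pi2)>0>\dot\zeta_o(\frac\pi2)$.

The integral $\int_0^{\pi/2}\sqrt{q/p}\,ds$ tends to $0$ as $\mu\to0$. As $\mu\to\infty$ it tends to
$\sqrt{2\Omega}\int_0^{\pi/2}r^{-1/2}\,ds$. This limit is at least $\pi$ by Jensen's inequality, because the mean of
$r$ is $\Omega/2$. Choose $\mu$ so that the integral equals $\frac\pi2$. Put $I=\sqrt{pq}$, and let $\vartheta$ be the
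Pr\"ufer angle, that is, the argument of $p\dot\zeta+\mathrm iI\zeta$. Then
\[
\dot\vartheta=\sqrt{q/p}+\frac{\dot I}{2I}\sin2\vartheta .
\]
Since $E<1$, we have $\dot r<0$ and hence $\dot I>0$ on $(0,\frac\pi2)$. The angle can cross a multiple of $\frac\pi2$
only upwards. The angle $\vartheta_o$ of $\zeta_o$ starts at $0$, and its speed exceeds $\sqrt{q/p}$ while it is in
$(0,\frac\pi2)$. So $\vartheta_o(\frac\pi2)>\frac\pi2$. The angle $\vartheta_e$ of $\zeta_e$ starts at $\frac\pi2$, and its
speed is less than $\sqrt{q/p}$ while it is in $(\frac\pi2,\pi)$. So $\vartheta_e(\frac\pi2)<\pi$. The two angles solve the
same scalar equation, hence $\vartheta_o<\vartheta_e$. At $s=\frac\pi2$ both therefore lie in $(\frac\pi2,\pi)$, which gives
the required signs.
\end{proof}

\subsection{Proof of Lemma \ref{l:packet}}

Let $\sigma$, $\xi^0$ and $a^0$ be as in Lemma~\ref{l:floquet}, and put $\rho=h^{1/2}$. In this proof $f=O_*(g)$ means that
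$f$ and each of its derivatives in the rescaled space variable $y$ are bounded by $C(\log R)^Cg$, uniformly for
$s\in[0,S_1]$. Here $C$ may depend on the order of the derivative and on the parameters of the lemma, but not on $R$ or
$\bar v$.

\medskip\noindent\emph{Step 1: the flow near $x_0$.}
Put $V(s,y)=\rho^{-1}\bar v(s,x_0+\rho y)$. Since $R^{-c}\le\rho^2$ and $\bar v$ takes values in $\pi_NH$, we have
$V=M_0y+O_*(\rho)$ on every fixed ball. The matrices $\mathrm e^{sM_0}$ are bounded. So Duhamel's formula shows that the flow
of $V$ satisfies
\[
X_s(y)=\mathrm e^{sM_0}y+O_*(\rho),\qquad|y|\le1 .
\]
All the functions below are defined on the image of the unit ball under $X_s$. Let $\mathbf D=\partial_s+V\cdot\nabla$ and
$M=\nabla V$. Define the phase by $\psi(s,X_s(y))=\xi^0(0)\cdot y$, and put $\xi=\nabla\psi$. Then
\[
\mathbf D\psi=0,\qquad\mathbf D\xi=-M^T\xi,\qquad\xi=\xi^0(s)+O_*(\rho),\qquad M=M_0+O_*(\rho).
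\]
Along the trajectories of $V$, the equation $\mathbf Da=\mathcal A(M,\xi)a$ is thus a perturbation of size $O_*(\rho)$ of the
system in Lemma~\ref{l:floquet}. By property (1) there and Duhamel's formula, their propagators from $s'$ back to $s$ differ
by $O_*(\rho\,\mathrm e^{\sigma(s'-s)})$.

\medskip\noindent\emph{Step 2: the amplitudes.}
We construct vector fields $a_j$ and functions $g_j$, for $j\ge0$, such that
\begin{equation}\label{e:wkb}
\mathbf Da_j-M^Ta_j+\mathrm i\xi g_j=-\nabla g_{j-1},\qquad\xi\cdot a_j=\mathrm i\Div a_{j-1},
\end{equation}
with $a_{-1}=0$ and $g_{-1}=0$. Given the previous terms, we express $g_j$ through $a_j$ by
\[
\mathrm i|\xi|^2g_j=\xi\cdot(M^T-M)a_j-\xi\cdot\nabla g_{j-1}-\mathrm i\,\mathbf D\Div a_{j-1}.
\]
The first equation in \eqref{e:wkb} then takes the form $\mathbf Da_j=\mathcal A(M,\xi)a_j+f_j$, and it implies
$\mathbf D(\xi\cdot a_j-\mathrm i\Div a_{j-1})=0$. So the second equation holds for all $s$ if it holds at $s=S_1$. The source
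$f_j$ is linear in the earlier terms and their space derivatives, with coefficients that are $O_*(1)$. No time derivative of
$V$ occurs, because
\[
\mathbf D\Div a_{j-1}=\Div\mathbf Da_{j-1}-\operatorname{tr}(M\nabla a_{j-1})
\]
and $\mathbf Da_{j-1}$ is given by \eqref{e:wkb}.

Fix a real smooth function $\chi_0\not\equiv0$ with compact support in the open unit ball. At time $S_1$ we let $a_0$ be the
orthogonal projection of $(\chi_0\circ X_{S_1}^{-1})\,a^0(S_1)$ on $\xi^\perp$, and we let
$a_j=\mathrm i|\xi|^{-2}\xi\Div a_{j-1}$ for $j\ge1$. We solve backward in time. By Step 1 and induction on $j$, all the terms
are supported in $X_s(\operatorname{supp}\chi_0)$, and
\begin{equation}\label{e:amp}
a_0=(\chi_0\circ X_s^{-1})\,a^0(s)+O_*(\rho\,\mathrm e^{-\sigma s}),\qquad a_j,\,g_j=O_*(\mathrm e^{-\sigma s}).
\end{equation}
For an integer $J$, put
\[
\tilde\varphi=\mathrm e^{\mathrm i\psi/\rho}\sum_{j=0}^J\rho^ja_j,\qquad
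\tilde g=\rho\,\mathrm e^{\mathrm i\psi/\rho}\sum_{j=0}^J\rho^jg_j .
\]
By \eqref{e:wkb},
\begin{equation}\label{e:resid}
\mathbf D\tilde\varphi-M^T\tilde\varphi+\nabla\tilde g=\rho^{J+1}\mathrm e^{\mathrm i\psi/\rho}\nabla g_J,
\qquad\Div\tilde\varphi=\rho^J\mathrm e^{\mathrm i\psi/\rho}\Div a_J .
\end{equation}

\medskip\noindent\emph{Step 3: back to the box.}
The field $\rho^{-3/2}\operatorname{Re}\tilde\varphi(s,(x-x_0)/\rho)$ is supported inside the box. Extend it to $\T$ by the three
reflections, call the result $\varphi^\sharp$, and put $\varphi=\mathcal P\varphi^\sharp$. Each derivative in $x$ costs at most a
factor $\rho^{-2}=h^{-1}$, up to powers of $\log R$. So by \eqref{e:amp} the $H^m$ norm of $\varphi^\sharp(s)$ is at most
$C(\log R)^Ch^{-m}\mathrm e^{-\sigma s}$. For $s\le1$ its $L^2$ norm is bounded below by a positive constant, since $a^0$ is real
and the mean of $\cos^2(\psi/\rho)$ against a smooth weight tends to $\frac12$. As $|\nabla\psi|$ is bounded below, repeated
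integration by parts shows that $|\pi_{N'}\varphi|$ is smaller than any power of $\rho$.

Finally take $J$ large. By \eqref{e:resid}, the difference $\varphi^\sharp-\varphi=\nabla\Delta^{-1}\Div\varphi^\sharp$ has $H^m$
norm at most $R^{-4}$. The field $\bar v$ has the mirror symmetries, so \eqref{e:resid} also gives
\[
\bigl|\mathcal P\bigl(\partial_s\varphi^\sharp+\bar v\cdot\nabla\varphi^\sharp-(\nabla\bar v)^T\varphi^\sharp\bigr)\bigr|\le R^{-4}.
\]
Since $\mathrm e^{-\sigma s}\ge R^{-1}$ on $[0,S_1]$, these bounds imply \eqref{e:pk1}--\eqref{e:pk3} for large $R$.\qed

\section{Moment bounds}\label{s:moments}

For $y\ge0$ and $n\ge1$, put
\[
\theta(y)=(1+y)^{\delta/2},\qquad
G(y)=\frac1{\mathrm e^{-\theta(y)}+n^{-1}\mathrm e^{\theta(y)}},\qquad
F(y)=\int_0^yG(y')\,dy'.
\]
For fixed $n$ the functions $F$ and $(1+y)G$ are bounded. As $n\to\infty$, $G$ increases to $\mathrm e^\theta$. Uniformly in $n$ we have
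\[
|G'|\le\theta'G,\qquad y\,\theta'(y)\le\theta(y),\qquad F(|x|^2)\le C\mathrm e^{2|x|^\delta}.
\]

\begin{prop}\label{p:moments}
There is a constant $C$ such that, for every solution, every $n\ge1$ and every $\lambda\in(0,1]$,
\[
\int_0^\infty\mathrm e^{-\lambda t}\,\E\,(\theta^2G)(|u_t|^2)\,dt\le\frac C\lambda+C\,\E F(|u_0|^2).
\]
\end{prop}

\begin{proof}
Write $w=(Id-\pi_N)u$, $G_t=G(|u_t|^2)$ and $\theta_t=\theta(|u_t|^2)$.

\medskip\noindent\emph{Step 1: the energy inequality.}
Apply It\^o's formula to $\mathrm e^{-\lambda t}F(\mathcal E_t)$. Since $F$ is increasing, the process $\Lambda$ gives a non-positive
contribution. The second order term is $2G'(|u|^2)|Qu|^2$, which is at most $C\theta_tG_t$. By [A2],
$\la Du,u\ra\ge C^{-1}|w|_1^2$. Hence
\begin{equation}\label{e:upper}
\int_0^\infty\mathrm e^{-\lambda t}\,\E\bigl[G_t|w_t|_1^2\bigr]\,dt
\le C\,\E F(|u_0|^2)+C\int_0^\infty\mathrm e^{-\lambda t}\,\E[\theta_tG_t]\,dt .
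\end{equation}

\medskip\noindent\emph{Step 2: large energy forces large dissipation.}
Let $R_1$ be a large constant and $\tau(r)=C_*r^{-1}\log r$. Put $K(t,r)=1/\tau(r)$ if $r\ge R_1/2$ and $0\le t\le2\tau(r)$, and
$K(t,r)=0$ otherwise. Then $\int K(t,r)\,dt\le2$, and $K(t,r)=0$ for $t>1$. We claim that for almost every $s$, almost surely on the
event $\{|u_s|\ge R_1\}$,
\begin{equation}\label{e:lower}
|u_s|^{2\delta}G_s\le G_s|w_s|_1^2+C\,\E\Bigl[\int_s^\infty K(t-s,|u_t|)\,G_t|w_t|_1^2\,dt\Bigm|\mathcal B_s\Bigr].
\end{equation}
We may assume that $\mathcal E_s=|u_s|^2$ almost surely. Put $X=|u_s|$. If $|w_s|_1\ge X^\delta$ there is nothing to prove. Otherwise
$R=|\pi_Nu_s|$ satisfies $|R-X|\le CX^\delta$. Put $T=\tau(R)$ and consider the three events
\[
\int_s^{s+T}|w_t|_1^2\,dt>R^{2\delta}T,\qquad
\sup_{[s,s+T]}|QW_t-QW_s|\le1,\qquad
\sup_{[s,s+T]}\mathcal E_t\le(X+1)^2 .
\]
Conditionally on $\mathcal B_s$, the first fails with probability at most $CR^{-1/8}$. This is Theorem~\ref{t:diss}, applied under the
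regular conditional law of the paths after time $s$. The second fails with probability at most $CT$, by Doob's inequality. So does the
third. Indeed, its failure requires the martingale $2\int_s^t\la Qu,dW\ra$ to reach $X$ while its quadratic variation is at most $CX^2T$.
If $R_1$ is large, the three events therefore hold together with conditional probability at least $\frac12$.

On their intersection, let $t_*<s+T$ be the first time at which $\int_s^{t_*}|w_t|_1^2\,dt=R^{2\delta}T$. Between $s$ and $t_*$ the path is
quiet in the sense of Section~\ref{s:dissipation}, so \eqref{e:low} gives
\[
X-CX^{2\delta}\le|\pi_Nu_t|\le|u_t|\le X+1\qquad\text{for }t\in[s,t_*].
\]
For these times $|\theta_t-\theta_s|\le C$, so that $G_t\ge C^{-1}G_s$. Moreover $T/2\le\tau(|u_t|)\le2T$, so that
$K(t-s,|u_t|)\ge1/(2T)$. The integral in \eqref{e:lower} is thus at least $C^{-1}R^{2\delta}G_s$, which proves the claim.

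\medskip\noindent\emph{Step 3: conclusion.}
We have $\theta_s^2\le C|u_s|^{2\delta}$ if $|u_s|\ge R_1$, and $\theta_s^2G_s\le C$ otherwise. Multiply \eqref{e:lower} by
$\mathrm e^{-\lambda s}$, take expectations and integrate in $s$. By Fubini's theorem, the properties of $K$ and \eqref{e:upper},
\[
\int_0^\infty\mathrm e^{-\lambda t}\,\E[\theta_t^2G_t]\,dt
\le\frac C\lambda+C\,\E F(|u_0|^2)+C\int_0^\infty\mathrm e^{-\lambda t}\,\E[\theta_tG_t]\,dt .
\]
The left-hand side is finite. Since $G\le\mathrm e^\theta$, we have $C\theta G\le\frac12\theta^2G+C'$ with $C'$ independent of $n$. The last
term can therefore be absorbed.
\end{proof}

\appendix
\section{Appendix}

\subsection{The geometry of modes}\label{ss:geometry}

Write $u=\sum_k\hat u_k\mathrm e^{\mathrm ik\cdot x}$ for $u\in H$. The symmetries read $\hat u_{\rf_ik}=\rf_i\hat u_k$. They imply that
$\hat u_k$ is purely imaginary, and that its $i$-th component vanishes whenever the $i$-th coordinate of $k$ does. Together with
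$k\cdot\hat u_k=0$, this shows that $\hat u_k=0$ unless $k$ has at least two non-zero coordinates. By [A1], two wave vectors have the same
length only if they are mirror images of each other.

Finite mode solutions of the Euler equations were classified in \cite{EHS} in two dimensions and in \cite{KY} in three. In our setting their
convex hull argument is short, and we give it in full.

\begin{proof}[Proof of Proposition~\ref{p:euler}]
The solution is analytic in time. Let $\Sigma$ be the set of $k$ for which $\hat v_k$ does not vanish identically, and suppose that
$\Sigma\ne\emptyset$. Fix a time at which all these coefficients are non-zero, and write $\hat v_k=\mathrm iv_k$ with $v_k\in\R^3$. The convex
hull $\Gamma$ of $\Sigma$ is invariant under the reflections. It is a polyhedron, or a polygon in a coordinate plane, and it has the origin in
its relative interior.

\medskip\noindent\emph{Step 1: two types of edges.}
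Consider a vertex $p$ of $\Gamma$ and an edge at $p$. Let $q\ne p$ be the point of $\Sigma$ on this edge that is nearest to $p$. Then $p$ and $q$
are linearly independent and $p+q\notin\Gamma$. Moreover $p+q$ is the sum of two points of $\Sigma$ in no other way, since both points would have
to lie on the edge. The Euler equation at the wave vector $p+q$ therefore says that
\begin{equation}\label{e:triad}
(v_p\cdot q)v_q+(v_q\cdot p)v_p\quad\text{is a multiple of }p+q .
\end{equation}
Let $n$ be a unit normal to $\Span(p,q)$, and write $v_k=a_kn+b_k\,n\times k$ for $k=p,q$. The vector in \eqref{e:triad} is a non-zero multiple of
$(b_pa_q-b_qa_p)\,n+b_pb_q\,n\times(q-p)$. Hence
\[
b_pa_q=b_qa_p,\qquad b_pb_q\,(|q|^2-|p|^2)=0 .
\]
Suppose that $b_p\ne0$. Then $b_q\ne0$, because $v_q\ne0$. So $|q|=|p|$, and $q$ is a mirror image of $p$. If the two differed in more than one
coordinate, one of them being the $i$-th, then $\rf_ip+\rf_iq$ would be a second decomposition of $p+q$. Hence $q=\rf_ip$ for some $i$. Then
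$\rf_in=n$ and $v_q=\rf_iv_p$, so that $a_q=a_p$ and $b_q=-b_p$. It follows that $a_p=0$. Every edge at $p$ is thus of one of two types:
\begin{itemize}
\item[(a)] $v_p$ is orthogonal to the plane through the edge and the origin;
\item[(b)] $v_p$ lies in that plane, and the edge joins $p$ to some $\rf_ip$ and contains no other point of $\Sigma$.
\end{itemize}

\medskip\noindent\emph{Step 2: $\Gamma$ is planar.}
Suppose not, and let $p$ be a vertex. Project the directions of the edges at $p$ on $p^\perp$. As the origin is interior to $\Gamma$, we obtain
distinct rays that are not contained in a closed half-plane. By Step 1 they lie on two perpendicular lines. So there are four edges, two of each
type. The two edges of type (b) are parallel to two different coordinate axes, and they lie in $\Span(p,v_p)$. This is therefore a coordinate plane.
We have shown that every vertex has exactly two non-zero coordinates.

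Say that $p=(p_1,p_2,0)$. An edge of type (a) at $p$ lies in the plane spanned by $p$ and the third axis. Its other endpoint is a vertex
$(tp_1,tp_2,z)$ with $z\ne0$. This vertex has one or three non-zero coordinates, which is a contradiction.

\medskip\noindent\emph{Step 3: the planar case.}
Say that $\Gamma$ lies in the plane of the first two coordinates. Then so do the vectors $v_k$, and all the edges are of type (b). Hence $\Gamma$ is a
rectangle with corners $(\pm p_1,\pm p_2,0)$, where $p_1,p_2>0$, and $\Sigma$ has no other point on its boundary. Let $\Psi$ be the stream function of
$v$ and $f=(\Delta+|p|^2)\Psi$. The Fourier support of $f$ is $\Sigma$ without the corners. Up to a sign, the vorticity equation is
\[
\partial_t\Delta\Psi=\partial_1\Psi\,\partial_2f-\partial_2\Psi\,\partial_1f .
\]
Suppose that $f\ne0$, and let $g(x_1)\mathrm e^{\mathrm ilx_2}$ be its part with the largest wave number in $x_2$. Then $0<l<p_2$. The corresponding part of
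$\Psi$ is a non-zero multiple of $\sin(p_1x_1)\mathrm e^{\mathrm ip_2x_2}$. The coefficient of $\mathrm e^{\mathrm i(l+p_2)x_2}$ in the vorticity equation gives
\[
p_2\sin(p_1x_1)\,g'=l\,p_1\cos(p_1x_1)\,g .
\]
So $g$ is a multiple of $(\sin p_1x_1)^{l/p_2}$ on $(0,\pi/p_1)$. This is impossible for a non-zero trigonometric polynomial. Hence $f=0$ and $v$ is a multiple
of a cell. The multiple is constant because cells are steady.
\end{proof}

\subsection{Proofs of the auxiliary results}\label{ss:aux}

The next identity is classical for isotropic turbulence \cite{MY}. We check it for a single field.

\begin{lem}\label{l:45}
Let $j_n$ denote the spherical Bessel functions, and put
\[
\mathfrak m(r)=\frac{15j_2(r)}{r^2}=\frac{15}{16}\int_{-1}^1(1-t^2)^2\cos(rt)\,dt .
\]
For every $u\in V_1$ and $\ell>0$,
\[
\mathcal S_\ell(u)=-\frac45\,\ell\sum_j\la B(u,u),e_j\ra\la u,e_j\ra\,\mathfrak m(|k_j|\ell),
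\]
and the sum of the absolute values of the terms is at most $C_\ell|u|^3$.
\end{lem}

\begin{proof}
Expanding the cube and using the symmetry $n\mapsto-n$ gives
\[
\mathcal S_\ell(u)=6\int_{\mathbf S^2}\int_\T(u(x)\cdot n)^2\,(u(x+\ell n)\cdot n)\,dx\,dn .
\]
For $\zeta\in\R^3$ and $r=|\zeta|$, three derivatives of $\int\mathrm e^{\mathrm i\zeta\cdot n}dn=j_0(r)$ give
\[
\int_{\mathbf S^2}n_an_bn_c\,\mathrm e^{\mathrm i\zeta\cdot n}\,dn
=\mathrm i(\delta_{ab}\zeta_c+\delta_{ac}\zeta_b+\delta_{bc}\zeta_a)\frac{j_2(r)}{r^2}
-\mathrm i\zeta_a\zeta_b\zeta_c\frac{j_3(r)}{r^3}.
\]
We apply Parseval's identity and use this formula with $\zeta=\ell k$. The terms containing $\zeta_c$ drop out, because $k\cdot\hat u_k=0$. What remains is
\[
\mathcal S_\ell(u)=-12\,\ell\sum_k\overline{\widehat{B(u,u)}_k}\cdot\hat u_k\;\frac{j_2(|k|\ell)}{(|k|\ell)^2},
\]
which is the claimed identity. The last statement follows from $|\la B(u,u),e_j\ra|\le C|k_j||u|^2$, from $|\mathfrak m(r)|\le Cr^{-3}$ and from
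$\sum_j|k_j|^{-4}<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ergodic}]
We follow the asymptotic coupling method in the form given in \cite{GMR}. For $\alpha\ge\frac54$ the space $V_\alpha$ embeds in $L^{12}$ and in
$W^{1,12/5}$. Hence
\[
|B(u,u)|_{-\alpha}\le C|u|\,|u|_\alpha,\qquad|\la B(z,u),z\ra|\le C|z|\,|z|_\alpha|u|_\alpha .
\]
By the first bound, It\^o's formula applies to $|u|^2$, so that $\Lambda=0$. This gives $\E\la Du,u\ra=\ep$ for stationary solutions. The second bound and
Gronwall's lemma give pathwise uniqueness. So \eqref{e:abs} defines a Markov process, whose invariant measures are the marginals of the stationary solutions.
By Theorem~\ref{t:energy} there is at least one invariant measure, and $|\cdot|_\alpha^2$ is integrable with respect to each of them.

It remains to show that any two ergodic invariant measures $\mu_1$ and $\mu_2$ coincide. Let $f$ be bounded and Lipschitz on $H$. By Birkhoff's theorem we can choose
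$x_1$ and $x_2$ such that, almost surely, the time averages of $f$ and of $|\cdot|_\alpha^2$ along the solution from $x_i$ converge to their means under $\mu_i$. Let $u$
be the solution from $x_1$, and let $\tilde u$ solve
\[
d\tilde u+[D\tilde u+B(\tilde u,\tilde u)]\,dt=K\pi_K(u-\tilde u)\,dt+Q\,dW_t,\qquad\tilde u_0=x_2 .
\]
By [A2] and the second bound above, $z=u-\tilde u$ satisfies
\[
\frac d{dt}|z|^2\le\bigl(-\gamma_K+C|u|_\alpha^2\bigr)|z|^2,
\]
where $C$ does not depend on $K$ and $\gamma_K\to\infty$ as $K\to\infty$. For $K$ large, $|z_t|$ therefore decays exponentially, almost surely. Then
$\int_0^\infty|KQ^{-1}\pi_Kz_t|^2\,dt$ is almost surely finite. By Girsanov's theorem and pathwise uniqueness, the law of $\tilde u$ on $[0,\infty)$ is absolutely
continuous with respect to the law of the solution from $x_2$. The time averages of $f$ along $\tilde u$ thus converge both to $\int f\,d\mu_2$ and to $\int f\,d\mu_1$.
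Hence $\mu_1=\mu_2$.
\end{proof}

\end{document}
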